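# Sharp propagation of chaos for the planar viscous vortex model at every viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $k$-particle marginals of the stochastic point vortex system on $\mathbb R^2$ converge at the optimal entropy rate $k^2/N^2$, for every positive viscosity and on every time interval. The initial vorticity may be any probability density in $L^p$ with $p>1$, or a vortex sheet. If it has a Gaussian moment, the estimate is uniform in time and decays algebraically. We also prove the corresponding $N$-particle stability estimates and a matching lower bound.

## 1. Introduction and results

Consider $N\ge2$ vortices in $\mathbb R^2$ with an exchangeable initial law,
$$dX^i_t=\frac1N\sum_{j\ne i}K(X^i_t-X^j_t)\,dt+\sqrt{2\sigma}\,dW^i_t,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2},\tag{1}$$
and the Navier–Stokes vorticity equation
$$\partial_t\rho+u\cdot\nabla\rho=\sigma\Delta\rho,\qquad u=K*\rho .\tag{2}$$
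Write $H(\mu|\nu)=\int\log\frac{d\mu}{d\nu}\,d\mu$ and $I(\mu|\nu)=\int|\nabla\log\frac{d\mu}{d\nu}|^2d\mu$. Let $f^k_t$ be the law of $(X^1_t,\dots,X^k_t)$ and put
$$\mathcal H_k(t)=H(f^k_t\,|\,\rho_t^{\otimes k}).$$
Our entropies are not divided by the number of particles.

### Previous results

Qualitative convergence is due to Osada [O2] and Fournier–Hauray–Mischler [FHM]. On the torus, Jabin and Wang [JW] bounded $\mathcal H_N$ uniformly in $N$, and Guillin–Le Bris–Monmarché [GLM] made the bound uniform in time.

On the plane, Feng and Wang [FW1] proved $\mathcal H_N(t)\le Ce^{Ct^2}(1+\mathcal H_N(0))$. They assume that $\rho_0\in W^{2,\infty}$ has a Gaussian upper bound and that $|\nabla\log\rho_0|^2+|\nabla^2\log\rho_0|\le C(1+|x|^2)$. In [FW2] they improved the factor to $C(1+t)^C$. Time-uniform bounds follow from Rosenzweig–Serfaty [RS] and Monmarché–Ren–Wang [MRW] when the logarithm of the ratio of $\rho_0$ to a Gaussian has bounded derivatives.

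These bounds give only $\mathcal H_k=O(k/N)$. Lacker [La] discovered that the right order for regular interactions is $k^2/N^2$. For vortices, this rate was proved at large viscosity by S. Wang [Wa] on the torus, and in [FW2] on the plane with the factor $(1+t)^C$. At arbitrary viscosity, [Wa] obtains $e^{Ck}/N^2$ on the torus for a short time, and leaves open whether the restriction on the viscosity can be lifted.

### New results

Let $\rho_0$ be a probability measure. We use two hypotheses.

- **(F)** There are $A,\alpha>0$ such that $\rho_0(B(z,r))\le Ar^\alpha$ for all balls.
- **(G)** $\int e^{a|x|^2}d\rho_0<\infty$ for some $a>0$.

Hypothesis (F) holds for every density in $L^p$, $p>1$, and for vortex sheets of bounded strength on a Lipschitz arc. The data of [FW1] satisfy both hypotheses.

**Theorem 1.** Let $\sigma>0$ and assume (F).

(a) For all $t\ge0$, $\ \mathcal H_N(t)\le C(1+t)^C(1+\mathcal H_N(0))$.

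(b) If $f_0^N=\rho_0^{\otimes N}$, then $\sup_{t\le T}\mathcal H_k(t)\le C_T\,k^2/N^2$ for all $T<\infty$ and $1\le k\le N$.

**Theorem 2.** Let $\sigma>0$ and assume (F) and (G). There is $\gamma>0$ such that, for all $t\ge0$:

(a) $\mathcal H_N(t)\le C(1+t)^{-\gamma}(1+\mathcal H_N(0))$.

(b) If $f_0^N=\rho_0^{\otimes N}$, then for all $1\le k\le N$,
$$\tfrac12\|f^k_t-\rho_t^{\otimes k}\|_{L^1}^2\le\mathcal H_k(t)\le \frac{C}{(1+t)^{\gamma}}\,\frac{k^2}{N^2}.$$

The constants depend only on $\sigma$ and $\rho_0$, and on $T$ where indicated.

**Proposition 3.** For every $\sigma>0$ there are a vortex patch $\rho_0$ and $t,c>0$ such that, if $f_0^N=\rho_0^{\otimes N}$, then $\mathcal H_k(t)\ge ck^2/N^2$ for all large $N$ and all $2\le k\le N$.

Theorem 2(a) replaces the growing factors of [FW1, FW2] by a decaying one, and removes all smoothness and positivity assumptions. Theorem 2(b) answers the question in [FW1, Remark 1.1] at every viscosity, uniformly in time. We treat equal circulations only, and parts (b) assume independent initial positions. The results of [FW2] allow signed circulations, and the large-viscosity results of [Wa, FW2] allow weakly correlated data.

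### Method

We write the short-range part of $K$ as the divergence of a bounded matrix supported in a small ball. Its effective strength is then controlled by the fraction of particles in such a ball. We condition the path law on the event that this fraction stays small. The conditioning adds a drift of negligible energy, and the hierarchy of [La, Wa] then closes at every viscosity.

For large times, hypercontractivity yields a $\chi^2$ bound on the full system. An orthogonal decomposition, used in a related way in [BDJ], reduces Theorem 2(b) to the first marginal. There we use the cancellation at the Oseen vortex found by Gallay and Wayne [GW].

## 2. Preliminaries

Rescaling time, we take $\sigma=1$ and $K=\kappa x^\perp/|x|^2$ with $\kappa>0$ arbitrary. We may assume $\alpha\le1$ and $\mathcal H_N(0)<\infty$. Balls are closed. Constants never depend on $N$, $k$ or the regularisation parameter $\varepsilon$ below. The *entropy inequality* is $\int\phi\,d\mu\le H(\mu|\nu)+\log\int e^\phi d\nu$.

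### The limit solution

Let $G_t=(4\pi t)^{-1}e^{-|x|^2/4t}$. By [GMO, Ka, O3], equation (2) has a solution with datum $\rho_0$, smooth for $t>0$, such that
$$c\,\rho_0*G_{ct}\le\rho_t\le C\rho_0*G_{Ct},\qquad\|\nabla^j\rho_t\|_\infty\le C_jt^{-1-j/2},\qquad\|\nabla^ju_t\|_\infty\le C_jt^{-(1+j)/2}.\tag{3}$$
It is unique in this class, since $\rho_0$ has no atoms. Together with (F), this gives
$$\rho_t(B(z,r))\le Cr^\alpha,\qquad\big\||K|*\rho_t\big\|_\infty^2\le C\|\rho_t\|_\infty\le Ct^{-1}\min(1,t^{\alpha/2}).\tag{4}$$
In particular $\int_0^T\|u_t\|_\infty^2dt<\infty$. So $d\bar X=u_t(\bar X)dt+\sqrt2\,dW$ is weakly well posed, and $\bar X_t$ has law $\rho_t$ if $\bar X_0$ has law $\rho_0$.

We often omit the index $t$. Put
$$s=\nabla\log\rho_t,\qquad v=s+\frac x{2t},\qquad[a]=\inf\Big\{\lambda>0:\int e^{|a|^2/\lambda^2}\rho_t\le2\Big\}.$$
Then $[\,\cdot\,]$ is a norm, and the entropy inequality gives
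$$\int|a|^2d\nu\le[a]^2\big(1+H(\nu|\rho)\big).\tag{5}$$

**Lemma 4.** For all $t>0$, $[s]\le Ct^{-1/2}$.

*Proof.* We use the shift argument of [Wf]. Fix a unit vector $e$ and let $\phi(r)=(2r-t)/t$. On $[t/2,t]$, shift $\bar X_r$ by $\lambda\phi(r)e$, apply Girsanov's theorem, and differentiate at $\lambda=0$. For test functions $\varphi$ this gives $E\,\partial_e\varphi(\bar X_t)=E[\varphi(\bar X_t)M]$, where
$$M=2^{-1/2}\int_{t/2}^t\big(\phi'(r)e-\phi(r)\,\partial_eu_r(\bar X_r)\big)\cdot dW_r .$$
Hence $e\cdot s(\bar X_t)=-E[M|\bar X_t]$. By (3), $\langle M\rangle\le C/t$, so $Ee^{ctM^2}\le2$. Jensen's inequality concludes the proof. ∎

### Regularisation and perturbed laws

From distinct initial points, (1) has a unique solution, and the particles never collide [O1]. Any probability solution of the Liouville equation with time-integrable Fisher information, as used in [JW, FW1], is the law of this process. Indeed, the drift is then integrable by Hardy's inequality, so the superposition principle [Tr] applies.

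Let $K^\varepsilon=\vartheta(|x|/\varepsilon)K$, where $0\le\vartheta\le1$ is smooth, vanishes near $0$ and equals $1$ on $[1,\infty)$. Put $u^\varepsilon=K^\varepsilon*\rho$ and consider
$$dX^i=\big(u_t(X^i)+b_i(t,X)\big)dt+\sqrt2\,dW^i,\qquad b_i=\frac1N\sum_{j\ne i}K^\varepsilon(x_i-x_j)-u^\varepsilon(x_i).\tag{6}$$
By (4) and dominated convergence, $\int_0^T\|u-u^\varepsilon\|_\infty^2dt\to0$. By Girsanov's theorem and the absence of collisions, the law of (6) converges in total variation to that of (1) on bounded time intervals. Entropy is lower semicontinuous, so **it suffices to prove Theorems 1 and 2 for (6)**. Until Section 8, $f_t^k$ and $\mathcal H_k$ refer to (6).

Fix $T\ge1$. Let $\mathbb P$ be the path law of (6) on $[0,T]$ started from $\rho_0^{\otimes N}$. Call a path law $\mathbb Q$ *admissible* if it is exchangeable and $\mathcal C:=H(\mathbb Q|\mathbb P)<\infty$. We denote its time marginals by $q_t$. By Girsanov theory under finite entropy [Le], under $\mathbb Q$ the process solves (6) with an additional adapted drift $\beta_t\in\mathbb R^{2N}$, and
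$$\mathcal C=H(q_0|\rho_0^{\otimes N})+\tfrac14E_{\mathbb Q}\int_0^T|\beta_t|^2dt.\tag{7}$$

**Lemma 5 (entropy balance).** Let $\pi_t$ be $\rho_t^{\otimes k}$ or $G_t^{\otimes k}$, and let $a$ be the corresponding drift, $(u(x_i))_i$ or $0$. Suppose $dZ=(a(t,Z)+\zeta_t)dt+\sqrt2\,dW$ with $E\int_0^T|\zeta|^2<\infty$. Let $p_t$ be the law of $Z_t$ and assume $H(p_0|\pi_0)<\infty$. Then
$$H(p_t|\pi_t)\le H(p_0|\pi_0)+\tfrac14E\int_0^t|\zeta|^2,\tag{8}$$
the function $I(p_t|\pi_t)$ is integrable on $[0,T]$, and, in integrated form between any two times,
$$\frac d{dt}H(p_t|\pi_t)\le-I(p_t|\pi_t)+E\Big[\zeta_t\cdot\nabla\log\frac{p_t}{\pi_t}(Z_t)\Big].\tag{9}$$

*Proof.* Inequality (8) follows from Girsanov's theorem. By (8), it suffices to prove (9) away from $t=0$, where $a$ is bounded. The density $p$ solves a Fokker–Planck equation with drift $w=a+E[\zeta_t|Z_t=\cdot\,]$.

Convolve $p$ and $\pi$ with the probability density proportional to $\exp(-\sqrt{1+|x/\delta|^2})$. The results $p^\delta,\pi^\delta$ have drifts $w_\delta=(pw)^\delta/p^\delta$ and $a_\delta=(\pi a)^\delta/\pi^\delta$. Their logarithmic gradients are bounded, so integration by parts with a cutoff gives
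$$\frac d{dt}H(p^\delta|\pi^\delta)=-I(p^\delta|\pi^\delta)+\int p^\delta(w_\delta-a_\delta)\cdot\nabla\log\frac{p^\delta}{\pi^\delta}.$$
As $\delta\to0$, the entropies converge by data processing and lower semicontinuity. By almost everywhere convergence and Jensen's inequality, $\sqrt{p^\delta}(w_\delta-a_\delta)\to\sqrt p\,(w-a)$ strongly in $L^2_{t,x}$. The identity then shows that $\sqrt{p^\delta}\,\nabla\log(p^\delta/\pi^\delta)$ is bounded in $L^2_{t,x}$. It converges weakly to $\sqrt p\,\nabla\log(p/\pi)$, and (9) follows. Young's inequality in (9) gives the integrability of $I$ down to $t=0$. ∎

## 3. Estimates at a fixed time

For each $\ell\in(0,\infty]$ there is a smooth splitting $K^\varepsilon=K_<+K_>$ with
$$K_<=\nabla\cdot V,\quad|V|\le C\mathbf 1_{|x|\le\ell},\quad\nabla\cdot K_<=0,\quad|K_<|\le\frac C{|x|},\quad|K_>|\le\frac C\ell.\tag{10}$$
To see this, write $r=|x|$. The row-wise divergence of $V=\psi(r)\,x^\perp\otimes x/r^2$ is $(r\psi)'x^\perp/r^2$. Take $\psi(r)=\frac\kappa r\int_0^r\vartheta(r'/\varepsilon)dr'$, multiplied by a smooth cutoff that equals $1$ for $r\le\ell/2$ and $0$ for $r\ge\ell$.

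The next lemma is a localised form of the weighted Pinsker inequality of [BV]. For a field $a$ with $0<[a]<\infty$, put $\rho^a=e^{|a|^2/(2[a]^2)}\rho$. By Cauchy–Schwarz, $\rho^a(B)\le\sqrt{2\rho(B)}$ for every set $B$.

**Lemma 6.** For every probability density $\nu$ and every function $w\ge0$,
$$\Big(\int w|a|\,|\nu-\rho|\Big)^2\le C[a]^2H(\nu|\rho)\int w^2(\nu+\rho^a),\tag{11}$$
$$\Big(\int w\,|\nabla(\nu-\rho)|\Big)^2\le C\Big(I(\nu|\rho)+\frac{H(\nu|\rho)}t\Big)\int w^2(\nu+\rho^s).\tag{12}$$

*Proof.* Let $h=\nu/\rho$, $\xi=|a|/[a]$ and $\phi(h)=h\log h-h+1$. By Cauchy–Schwarz, (11) follows from the pointwise bound
$$\xi^2(h-1)^2\le C\phi(h)\,(h+e^{\xi^2/2}).$$
If $h\le e^{2+\xi^2/4}$, use $(h-1)^2\le C\phi(h)(1+h)$ and $\xi^2(1+h)\le Ce^{\xi^2/2}$. Otherwise use $\phi(h)\ge h\xi^2/4$.

For (12), write $\nabla(\nu-\rho)=\nu\nabla\log h+s(\nu-\rho)$ and apply Cauchy–Schwarz, (11) and Lemma 4. ∎

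Let $g$ be an exchangeable law of $k$ points. Let $H_j$ and $I_j$ be the entropy and Fisher information of its $j$-point marginal relative to $\rho^{\otimes j}$, and assume that $H=H_k$ and $I=I_k$ are finite. Let $\nu_j$ be the conditional law of $x_{j+1}$ given $x_1,\dots,x_j$. Then
$$E\,H(\nu_j|\rho)=H_{j+1}-H_j,\qquad E\,I(\nu_j|\rho)=\frac{I_{j+1}}{j+1},\tag{13}$$
and both quantities are nondecreasing in $j$ by convexity.

Say that $g$ is *$(\ell,m)$-spread* if $\rho$, and almost surely each $\nu_j$ with $0\le j\le k/2$, give mass at most $m$ to every ball of radius $\ell$. Every law is $(\ell,1)$-spread. Define
$$\Phi_k(g)=\sum_{i\le k}\int\Big(\frac1k\sum_{j\le k,\,j\ne i}K^\varepsilon(x_i-x_j)-u^\varepsilon(x_i)\Big)\cdot\nabla_i\log\frac g{\rho^{\otimes k}}\,dg .$$

**Lemma 7.** We have
$$|\Phi_k(g)|\le C\eta\,t^{-1/2}\sqrt{(1+H)(I+H/t)}\tag{14}$$
in each of the following cases:

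1. $g$ is $(\ell,m)$-spread and $\eta=\sqrt t/\ell+\min(1,t^{\alpha/4})+m^{1/4}$.
2. (G) holds and $\eta=\sqrt t\,[v]+t\,[u^\varepsilon\cdot s]$.

Consequently, by Young's inequality, for $0<\lambda\le1$,
$$\lambda|\Phi_k(g)|\le\tfrac14I+C\frac{\eta+\eta^2}t\big(\lambda^2(1+H)+H\big).\tag{15}$$

*Proof.* We may assume $m\le1$. For $1\le n<k$ and a function $Z(x,y)$, put
$$S(y)=\frac1n\sum_{i\le n}\Big(Z(x_i,y)-\int Z(\cdot,y)\,d\rho\Big).$$
Let $y$ be either a fixed point or $x_k$. Let $\mu_i$ be the law of $x_i$ given $(y,x_1,\dots,x_{i-1})$. Orthogonality of martingale differences and (13) give
$$E|S(y)|^2\le\frac2nE|Z(x_1,y)|^2+\frac2n\sum_{i\le n}E\Big|\int Z(\cdot,y)\,d(\mu_i-\rho)\Big|^2,\qquad\sum_{i\le n}E\,H(\mu_i|\rho)\le H.\tag{16}$$

*Long range.* Take $n=k-1$, $y=x_k$ and $Z=K_>(y-x)$. By (16), Pinsker's inequality and Cauchy–Schwarz, $K_>$ contributes at most $C\ell^{-1}\sqrt{(1+H)I}$ to $|\Phi_k|$. For $k=1$ this bound is immediate.

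*Short range.* Let $u_<=K_<*\rho$. For a field $a$, let $\phi_a(x,y)$ be the function $K_<(x-y)\cdot a(x)$, centred with respect to $\rho$ in both variables. Since $K_<$ is divergence free, its contribution to $\Phi_k$ is
$$-(k-1)E\,\phi_s(x_1,x_k)+E\,(u_<\cdot s)(x_1).\tag{17}$$
The last term equals $-E[u_<(x_1)\cdot\nabla_1\log(g/\rho^{\otimes k})]$. Its absolute value is at most $\|u_<\|_\infty\sqrt I$, which is acceptable by (4).

For $k\ge2$, take $n=\lfloor k/2\rfloor$ and $Z(x,y)=V(x-y)^{\mathsf T}a(x)$. Exchangeability and integration by parts in $y$ give
$$E\,\phi_a(x_1,x_k)=E\int S\cdot\nabla(\nu_n-\rho).$$
We claim that
$$E\int|S|^2(\nu_n+\rho^s)\le\frac Ck\sqrt m\,[a]^2(1+H).$$
Apply (16) with $y=x_k$ for the $\nu_n$ part, and with fixed $y$ for the $\rho^s$ part. By (11) with $w=\mathbf 1_{B(y,\ell)}$, the sum in (16) is at most $C\sqrt m\,[a]^2H$. The terms $E|Z|^2$ contribute at most $CE\big[|a(x_1)|^2(\nu_1+\rho^s)(B(x_1,\ell))\big]$, which is at most $C\sqrt m\,[a]^2(1+H)$ by (5). This proves the claim.

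By (13), $E\,I(\nu_n|\rho)\le I/k$ and $E\,H(\nu_n|\rho)\le2H/k$. So (12) yields
$$k\,|E\,\phi_a(x_1,x_k)|\le Cm^{1/4}[a]\sqrt{(1+H)(I+H/t)}.\tag{18}$$
Taking $a=s$ proves case 1.

For case 2, take $\ell=\infty$ and $m=1$. The function $K^\varepsilon(x-y)\cdot x$ is antisymmetric in $(x,y)$, so $E\phi_s=E\phi_v$. Apply (18) with $a=v$. Since $\int u^\varepsilon\cdot s\,\rho=0$, inequality (11) bounds the last term of (17) by $C[u^\varepsilon\cdot s]\sqrt H$. ∎

## 4. Clusters

For $x\in(\mathbb R^2)^N$, let $1+\mathfrak n(x,\ell)$ be the largest number of points $x_i$ in a ball of radius $\ell$. For an exchangeable law, $(N-j)\nu_j(B)$ is the conditional expectation of the number of points $x_{j+1},\dots,x_N$ in $B$. Therefore:

> **(S)** If $1+\mathfrak n(x,\ell)\le Nm$ almost surely, and $\rho(B)\le m$ for all balls of radius $\ell$, then every marginal is $(\ell,2m)$-spread.

**Lemma 8.** Let $x_1,\dots,x_N$ be independent with law $\rho_t$, for any $t\ge0$. Put
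$$\Xi(x,\ell)=\int_0^\ell\mathfrak n(x,r)\frac{dr}r,\qquad L(x)=\sup_{\ell>0}\big(\mathfrak n(x,\ell)-C_1N\ell^{\alpha/2}\big).$$
For a suitable constant $C_1$,
$$E\,e^{\alpha\Xi(x,\ell)/4}\le e^{CN\ell^{\alpha/2}},\qquad P(L>y)\le Ce^{-cy}.$$

*Proof.* Let $r_j=\inf\{r>0:\#\{i<j:|x_i-x_j|\le2r\}>Nr^{\alpha/2}\}$. Markov's inequality and (4), summed over dyadic scales below $r$, give
$$P(r_j<r\mid x_1,\dots,x_{j-1})\le Cr^{\alpha/2}.$$
Listing the points of a ball by increasing index shows that $\mathfrak n(x,r)\le Nr^{\alpha/2}+\#\{j:r_j\le r\}$. Thus
$$\Xi(x,\ell)\le CN\ell^{\alpha/2}+\sum_j\log_+(\ell/r_j).$$
The conditional expectation of $\max(1,\ell/r_j)^{\alpha/4}$ is at most $1+C\ell^{\alpha/2}$. This proves the first bound.

Put $z=N\ell^{\alpha/2}$. Since $\mathfrak n(x,\ell)\le\Xi(x,e\ell)$, we have $E[e^{\alpha\mathfrak n(x,\ell)/4}-1]\le e^{Cz}-1$. For $y\ge1$ and $C'$ large, Markov's inequality gives
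$$P(\mathfrak n(x,\ell)>y+C'z)\le Ce^{-\alpha y/4}ze^{-z}.$$
Sum over dyadic $\ell$ and use the monotonicity of $\mathfrak n$ in $\ell$. ∎

**Lemma 9.** Let $t'\ge0$, $0<\tau\le\ell^2$ and $y\ge1$. With $\mathbb P$-probability at least $1-2e^{-Ny^2}$,
$$\sup_{t'\le t\le t'+\tau}\mathfrak n(X_t,\ell)\le\mathfrak n(X_{t'},3\ell)+CNy\sqrt\tau/\ell.$$

*Proof.* Take a smooth $\varphi$ with $\mathbf 1_{B(0,2)}\le\varphi\le\mathbf 1_{B(0,3)}$, and put $\varphi_z=\varphi((\cdot-z)/\ell)$ for $z\in\ell\mathbb Z^2$. Every ball of radius $\ell$ lies in some $B(z,2\ell)$. So it suffices to bound the increments of $\sum_i\varphi_z(X^i_t)$ uniformly in $z$.

The interaction contributes the drift
$$\frac1{2N}\sum_{i\ne j}K^\varepsilon(X^i-X^j)\cdot\big(\nabla\varphi_z(X^i)-\nabla\varphi_z(X^j)\big).$$
The total drift is therefore bounded by $CN(\ell^{-2}+\ell^{-1}t^{-1/2})$, whose integral is at most $CN\sqrt\tau/\ell$.

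The martingale parts form a Hilbert-space-valued martingale $M=(M_z)_z$ with $\langle M\rangle:=\sum_z\langle M_z\rangle\le Q:=CN\tau/\ell^2$. As in [Pi], Itô's formula shows that $\cosh(\lambda|M|)e^{-\lambda^2\langle M\rangle/2}$ is a supermartingale. Hence $\mathbb P(\sup|M|>R)\le2e^{-R^2/2Q}$. Take $R=y\sqrt{2NQ}$. ∎

Apply Lemma 9 with $t'=0$, $\tau=2^{-j}$, $\ell=\tau^{1/4}$ and $y=\sqrt{j+1}$, for all $j\ge0$. For a suitable $C_2$, the event
$$\Omega_0=\big\{\mathfrak n(X_t,t^{1/4})\le\mathfrak n(X_0,4t^{1/4})+C_2Nt^{1/8}\ \text{ for all }t\in(0,1]\big\}$$
satisfies $\mathbb P(\Omega_0^c)\le4e^{-N}$.

## 5. The $N$-particle estimate

We first control an initial layer. The first bound below adapts Nash's entropy and moment argument [Na, O3].

**Lemma 10.** For admissible $\mathbb Q$ and $t\le1$, we have $H(q_t|\rho_t^{\otimes N})\le C(N+\mathcal C)$. If $\mathbb Q(\Omega_0)=1$, then $H(q_t|\rho_t^{\otimes N})\le C(Nt^{\alpha/8}+\mathcal C)$.

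*Proof.* Condition on $X_0=x$, and let $p_t$ be the law of $Y=X_t-x$. Write
$$\mathsf H=H(p_t|G_t^{\otimes N}),\quad\mathsf I=I(p_t|G_t^{\otimes N}),\quad\mathsf J=\int\frac{|\nabla p_t|^2}{p_t},\quad D=E|Y|^2.$$
Expanding the square gives $\mathsf J+D/(4t^2)=\mathsf I+2N/t$.

Use (10) with $\ell=t^{1/4}$. The drift of $Y$ is $b^<+\tilde\beta$, where $b^<_i=\frac1N\sum_{j\ne i}K_<(X^i-X^j)$ and
$$\mathsf B:=E|\tilde\beta|^2\le2E|\beta|^2+CNt^{\alpha/2-1}.$$
Since $b^<$ is divergence free, (9) gives
$$\dot{\mathsf H}\le-\mathsf I+\Theta+E\Big[\tilde\beta\cdot\Big(\nabla\log p+\frac Y{2t}\Big)\Big],\tag{19}$$
where
$$\Theta=\frac{E[b^<\cdot Y]}{2t}=\frac1{2tN}\sum_{i\ne j}E\big[Y_i\cdot V(X^i-X^j)\nabla_j\log p\big].$$
If $\mathfrak n(X_t,\ell)\le Nm$ almost surely, each particle has at most $Nm$ neighbours within distance $\ell$. Cauchy–Schwarz then gives
$$|\Theta|\le Cm\sqrt{D\mathsf J}/t\le Cm(\mathsf I+2N/t).\tag{20}$$

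*General case.* Take $m=1$. The quantity $d=D/(4t)-N$ satisfies $\dot d=-d/t+\Theta+E[\tilde\beta\cdot Y]/(2t)$. Put $\mathsf F=\mathsf H-(1-\lambda)d$. For a small constant $\lambda>0$, (19) and the first bound in (20) yield
$$\dot{\mathsf F}\le-\mathsf J-\frac{\lambda D}{4t^2}+\frac{2N}t+\lambda\Theta+E\Big[\tilde\beta\cdot\Big(\nabla\log p+\frac{\lambda Y}{2t}\Big)\Big]\le-\frac\lambda2\mathsf I+\frac{2N}t+C\mathsf B.$$
The Gaussian logarithmic Sobolev inequality gives $t\mathsf I\ge\mathsf H\ge\mathsf F-N$. By (8), $\mathsf F$ is bounded above near $t=0$. Integrating with the factor $t^{\lambda/2}$ gives $\mathsf F\le C(N+\int_0^t\mathsf B)$.

The entropy inequality gives $(1-\lambda/2)D/(4t)\le\mathsf H+N\log(2/\lambda)$. Hence $\mathsf F\ge\frac\lambda2\mathsf H-CN$, and
$$\mathsf H(t)\le C\Big(N+\int_0^t\mathsf B\Big).\tag{21}$$

*Case $\mathbb Q(\Omega_0)=1$.* Now (20) holds with the nondecreasing function $m(t)=\mathfrak n(x,4t^{1/4})/N+C_2t^{1/8}$. If $m(t)$ is below a small constant, then (19) and (20) give $\dot{\mathsf H}(r)\le CNm(r)/r+C\mathsf B(r)$ on $(0,t]$. Otherwise $N\le C\int_t^{2t}Nm(r)\,dr/r$, and we use (21). In both cases,
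$$\mathsf H(t)\le C\int_0^{2t}Nm(r)\frac{dr}r+C\int_0^t\mathsf B\le C\Big(\Xi(x,5t^{1/4})+Nt^{\alpha/8}+E\int_0^t|\beta|^2\Big).\tag{22}$$
By Lemma 8 and the entropy inequality, $\int\Xi(x,5t^{1/4})\,q_0(dx)\le C(\mathcal C+Nt^{\alpha/8})$.

*Change of reference measure.* Let $\pi^x_t$ be the law of the displacements of $N$ independent copies of $\bar X$ started at $x$. Girsanov's theorem and (4) give
$$\log\int\frac{(G_t^{\otimes N})^2}{\pi_t^x}\le\frac N2\int_0^t\|u\|_\infty^2\le CNt^{\alpha/2}.$$
By the entropy inequality, $H(p_t|\pi^x_t)\le2\mathsf H+CNt^{\alpha/2}$. Finally, the chain rule gives
$$H(q_t|\rho_t^{\otimes N})\le H(q_0|\rho_0^{\otimes N})+\int H(p_t|\pi_t^x)\,q_0(dx).$$
Insert (21) or (22) and use (7). ∎

**Proposition 11.** For admissible $\mathbb Q$ and $t\le T$,
$$H(q_t|\rho_t^{\otimes N})\le C(1+t)^C\big(1+H(\mathbb Q|\mathbb P)\big),$$
with $C$ independent of $T$.

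*Proof.* Write $H(t)$ for the left side. By (9) and (15),
$$\dot H\le C\frac{\eta+\eta^2}t(1+H)+E_{\mathbb Q}|\beta|^2.\tag{23}$$
For $t\ge1$, take $\ell=\sqrt t$ and $m=1$, so that $\eta=3$. It therefore suffices to treat $t\le1$.

Define $\Lambda=\min(N,\lfloor L(X_0)\rfloor+1)$ on $\Omega_0$, and $\Lambda=N$ elsewhere. This variable is permutation invariant and takes values in $\{1,\dots,N\}$. By Section 4, $E_{\mathbb P}e^{c\Lambda}\le C$.

Suppose first that $\mathbb Q(\Lambda=j)=1$. We claim that $H(t)\le C(j+\mathcal C)$ for $t\le1$. For $j=N$, this is Lemma 10. For $j<N$ we have $\mathbb Q(\Omega_0)=1$, and Lemma 10 proves the claim up to time $t_*=(j/N)^{8/\alpha}$. For $t_*\le t\le1$, almost surely,
$$1+\mathfrak n(X_t,t^{1/4})\le1+j+CNt^{\alpha/8}\le CNt^{\alpha/8}.$$
By (S), inequality (23) then holds with $\eta\le Ct^{\alpha/32}$. Its coefficient is integrable on $(0,1)$, and Gronwall's lemma proves the claim.

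In general, put $p_j=\mathbb Q(\Lambda=j)$ and $\mathbb Q_j=\mathbb Q(\,\cdot\,|\Lambda=j)$. Then
$$\sum_jp_jH(\mathbb Q_j|\mathbb P)=\mathcal C-\sum_jp_j\log p_j\le\mathcal C+E_{\mathbb Q}\Lambda,$$
where we used $\sum_{j\ge1}e^{-j}\le1$. The entropy inequality gives $E_{\mathbb Q}\Lambda\le C(1+\mathcal C)$. Convexity of entropy finishes the proof. ∎

The law of (6) started from $f_0^N$ is admissible, with $\mathcal C=\mathcal H_N(0)$. **This proves Theorem 1(a).**

**Corollary 12.** Let $f_0^N=\rho_0^{\otimes N}$ and $h_t=f^N_t/\rho_t^{\otimes N}$. There is $\theta=\theta(T)\in(0,1)$ such that $\int h_t^{1+\theta}\rho_t^{\otimes N}\le e$ for all $t\le T$.

*Proof.* Let $1/\theta>1$ bound the factor $C(1+T)^C$ in Proposition 11. Put $d\mathbb Q=Z^{-1}(h_t(X_t)\wedge M)^\theta d\mathbb P$, where $Z$ is the normalising constant. Then
$$\log Z\le\theta\int\log h_t\,dq_t-\mathcal C\le\theta H(q_t|\rho_t^{\otimes N})-\mathcal C\le1.$$
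Let $M\to\infty$. ∎

## 6. Proof of Theorem 1(b)

In this section constants may depend on $T$. By Theorem 1(a), we may assume that $N$ is large. Let $\delta>0$ be a small constant, to be fixed in Step 3.

**Step 1: an event without large clusters.** We construct $t_0\in(0,1]$ and functions $\ell(t)$ and $m(t)\le\delta$, all independent of $N$, with these properties:

- On $(0,t_0]$, $\ell(t)=t^{1/4}$ and $m(t)=C_3t^{\alpha/40}$.
- On $(t_0,T]$, $\ell(t)$ is a positive constant and $m(t)=\delta$.
- $\rho_t(B)\le m(t)$ for every ball of radius $\ell(t)$.
- The event $\Omega_1=\{\mathfrak n(X_t,\ell(t))\le Nm(t)\text{ for all }t\in(0,T]\}$ satisfies $p:=\mathbb P(\Omega_1^c)\le CN^{-3}$.

Outside an event of probability $CN^{-3}$, the event $\Omega_0$ holds, $L(X_0)\le\sqrt N$, and $\mathfrak n(X_0,N^{-5/\alpha})=0$. The last property follows from a union bound over pairs. Together they give $\mathfrak n(X_0,r)\le CNr^{\alpha/10}$ for $r\le4$. Hence $\mathfrak n(X_t,t^{1/4})\le C_3Nt^{\alpha/40}$ for $t\le1$. Enlarge $C_3$ so that the third property holds for $t\le t_0$, and choose $t_0$ with $C_3t_0^{\alpha/40}\le\delta$.

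For later times, fix $\ell$ so small that $C_1(3\ell)^{\alpha/2}\le\delta/4$ and $\rho_t(B(z,\ell))\le\delta$ for all $t,z$. Lemma 8, Corollary 12 and Hölder's inequality give, for each $t\le T$,
$$\mathbb P\big(\mathfrak n(X_t,3\ell)>\delta N/2\big)\le\mathbb P\big(L(X_t)>\delta N/4\big)\le Ce^{-cN}.$$
Use this on a time grid whose mesh is a small multiple of $\delta^2\ell^2$. Between grid points, use Lemma 9 with $y=1$. This completes the construction.

**Step 2: conditioning.** Let $\mathbb Q=\mathbb P(\,\cdot\,|\Omega_1)$. It is admissible, with $\mathcal C=-\log(1-p)\le CN^{-3}$. Let $H_k$, $I_k$ and $\nu_k$ refer to $q_t$, and let $q_t^k$ be its $k$-point marginal. By Proposition 11, $H_k\le H_N\le C$.

Define $t_*<t_0$ by $m(t_*)=1/(2N)$. For $t\le t_*$, no two particles are within distance $t^{1/4}$ under $\mathbb Q$. Thus $|b|^2\le CNt^{\alpha/2-1}$, and (7) and (8) give
$$H_N(t)\le C\mathcal C+CNt_*^{\alpha/2}\le CN^{-3}\qquad(t\le t_*).\tag{24}$$
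For $t\ge t_*$ we have $1+\mathfrak n(X_t,\ell)\le3Nm$. By (S), every $q_t^k$ is $(\ell,6m)$-spread.

**Step 3: the hierarchy.** Apply (9) to the first $k$ particles. This gives
$$\dot H_k\le-I_k+\frac kN\Phi_k(q^k_t)+\sqrt{I_k}\Big(\sqrt{R_k}+\sqrt{E|\beta|^2}\Big),$$
where $R_N=0$ and, for $k<N$,
$$R_k=k\Big(\frac{N-k}N\Big)^2E\big|K^\varepsilon*(\nu_k-\rho)(x_1)\big|^2.$$
The definition of $\Omega_1$ gives the almost sure bound
$$\frac{N-k}N\,\nu_k(B(x_1,\ell))\le m.$$
Estimate the $K_>$ part of $R_k$ by Pinsker's inequality. For $K_<*(\nu_k-\rho)=V*\nabla(\nu_k-\rho)$, use (12) with $w=\mathbf 1_{B(x_1,\ell)}$. Together with (13), this gives
$$R_k\le C_4\sqrt\delta\,I_{k+1}+C_4\Big(\frac1{\ell^2}+\frac{\sqrt m}t\Big)k(H_{k+1}-H_k),$$
where $C_4$ does not depend on $\delta$. Fix $\delta$ so that $2C_4\sqrt\delta\le1/32$.

Now apply (15) with $\lambda=k/N$ and use $H_k\le C$. On $[t_*,T]$ we obtain
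$$\dot H_k\le-\frac{I_k}2+\mathbf 1_{k<N}\Big(\frac{I_{k+1}}{32}+\omega k(H_{k+1}-H_k)\Big)+\omega\Big(H_k+\frac{k^2}{N^2}\Big)+2E|\beta|^2,\tag{25}$$
where $\omega(t)=Ct^{\alpha/160-1}$ is integrable on $(0,T)$.

**Step 4: solving the hierarchy.** As in [Wa], we take weighted sums. Fix $j\le N/2$, and put $w_k=(k+j)^{-4}$ and $Z=\sum_{k\le N}w_kH_k$.

Since $w_{k-1}\le16w_k$, the Fisher terms in (25) have a nonpositive weighted sum. Since $(k-1)w_{k-1}-kw_k\le Cw_k$ and $H_N\le C$, summation by parts gives
$$\sum_{k<N}w_kk(H_{k+1}-H_k)\le CZ+CN^{-3}.$$
Also $\sum_kw_kk^2\le C/j$. Therefore
$$\dot Z\le C\omega\Big(Z+\frac1{jN^2}\Big)+CE|\beta|^2.$$
By (7), (24) and Gronwall's lemma, $Z\le C/(jN^2)$ on $[0,T]$. Since $H_k$ increases with $k$, we have $Z\ge H_j\sum_{k=j}^{2j}w_k\ge cj^{-3}H_j$. Hence $H_j\le Cj^2/N^2$. For $j>N/2$, the same bound follows from $H_N\le C$.

**Step 5: removing the conditioning.** If $p>0$, the law $\mathbb P(\,\cdot\,|\Omega_1^c)$ is admissible with $\mathcal C=\log(1/p)$. By convexity and Proposition 11,
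$$\mathcal H_k(t)\le H_k(t)+Cp\big(1+\log(1/p)\big)\le Ck^2/N^2.\qquad\blacksquare$$

## 7. Proof of Theorem 2

Assume (F) and (G). Theorem 1 covers bounded time intervals, so only large times remain. The use of self-similar variables and of a logarithmic Sobolev inequality for $\rho_t$ follows the strategy of [GLM, RS, MRW].

**Proposition 13.** There are $T_0\ge1$ and $\gamma_0\in(0,1/4)$ such that, for $t\ge T_0$ and all probability densities $\nu$,
$$\sqrt t\,[v]+t\,[u^\varepsilon\cdot s]\le Ct^{-\gamma_0},\tag{26}$$
$$H(\nu|\rho_t)\le Ct\,I(\nu|\rho_t).\tag{27}$$

*Proof.* Put $R(y)=t\rho_t(\sqrt t\,y)$. For $t\ge1$, (3) and (G) give $ce^{-C|y|^2}\le R\le Ce^{-c|y|^2}$ and $\|\nabla^2R\|_\infty\le C$.

Since $\int x\cdot u\,\rho=0$, we have, as in [GW],
$$\frac d{dt}H(\rho_t|G_t)=-I(\rho_t|G_t)\le-\frac1tH(\rho_t|G_t).$$
Hence $\|R-G_1\|_1\le Ct^{-1/2}$. By interpolation, $R-G_1$ decays algebraically in $C^1$. Also $|\nabla R|^2\le2R\|\nabla^2R\|_\infty$, because $R\ge0$, so $\nabla R$ has a Gaussian bound. Taking geometric means, we get, for some $\gamma_0\in(0,1/4)$,
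$$|R-G_1|+|\nabla(R-G_1)|\le Ct^{-\gamma_0}e^{-c|y|^2}.\tag{28}$$

The field $K^\varepsilon*G_t$ is orthogonal to $x$. Therefore $x\cdot u^\varepsilon(x)=\int K^\varepsilon(x-z)\cdot z\,(\rho_t-G_t)(z)\,dz$, and likewise for $u$. From (28),
$$\|x\cdot u^\varepsilon\|_\infty+\sqrt t\,\|\nabla(x\cdot u)\|_\infty+t\|\nabla(u-K*G_t)\|_\infty\le Ct^{-\gamma_0}.\tag{29}$$
Since $\nabla(K*G_1)$ vanishes at infinity, there are $r_0$ and $T_0$ such that, for $t\ge T_0$,
$$|\nabla u|\le\frac1{4t}\ \text{ on }\{|x|\ge r_0\sqrt t\},\qquad|v|\le Ct^{-1/2-\gamma_0}\ \text{ on }\{|x|\le r_0\sqrt t\}.\tag{30}$$

*Proof of (26).* A direct computation shows that $J=2t\nabla\rho+x\rho=2t\,v\rho$ satisfies
$$(\partial_t+u\cdot\nabla-\Delta)J_i=-\partial_iu\cdot J+\rho\,\partial_i(x\cdot u).$$
Let $\mathcal S_{t,r}$ be the propagator of the operator on the left. We have $\mathcal S_{t,r}(a\rho_r)=\rho_t\,E[a(\bar X_r)|\bar X_t=\cdot\,]$. By Jensen's inequality, the map $a\mapsto\mathcal S_{t,r}(a\rho_r)/\rho_t$ does not increase the norm $[\,\cdot\,]$.

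Let $y(t)=[2t\,v]$, which is at most $C\sqrt t$ by Lemma 4 and the Gaussian bound on $R$. Duhamel's formula, (3), (29) and (30) give
$$y(t)\le y(T_0)+\int_{T_0}^t\Big(\frac{y(r)}{4r}+Cr^{-1/2-\gamma_0}\Big)dr.$$
Thus $y(t)\le Ct^{1/2-\gamma_0}$. Since $u^\varepsilon\cdot s=u^\varepsilon\cdot v-x\cdot u^\varepsilon/(2t)$, (26) follows from (4) and (29).

*Proof of (27).* By scaling, we work with $R$. Let $\nu=\varphi^2R$ be a probability density with $\varphi\in C_b^1$. Expanding $I(\nu|G_1)$ gives $\int|y|^2\nu\le4I(\nu|G_1)+8$. We also have $H(\nu|G_1)\le I(\nu|G_1)$. The lower bound on $R$, followed by (5) and (26), therefore gives
$$H(\nu|R)+\int|y|^2\nu\le C\big(1+I(\nu|G_1)\big)\le C\big(1+I(\nu|R)\big)+Ct^{-2\gamma_0}H(\nu|R).$$
After increasing $T_0$, the last term is absorbed. This yields a defective logarithmic Sobolev inequality for $R$, and also
$$\int|y|^2\varphi^2R\le C\int(\varphi^2+|\nabla\varphi|^2)R.$$
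Hence $\int\varphi^2R\le2\int_B\varphi^2R+\int|\nabla\varphi|^2R$ for a fixed large ball $B$. On $B$, the density $R$ is bounded above and below. Subtracting from $\varphi$ its mean over $B$, we obtain a Poincaré inequality for $R$, uniformly in $t$.

A defective logarithmic Sobolev inequality and a Poincaré inequality together imply a logarithmic Sobolev inequality without defect (Rothaus; see [BGL, §5.1]). This is (27). ∎

Inequality (27) tensorises, and it implies a Poincaré inequality for $\rho_t^{\otimes N}$ with constant $Ct$. With (26), case 2 of Lemma 7 then gives $|\Phi_N(g)|\le Ct^{-\gamma_0}(I+1/t)$. So there is $T_1\ge T_0$ such that, for $t\ge T_1$ and every exchangeable $g$,
$$H\le CtI,\qquad|\Phi_N(g)|\le\tfrac14I+Ct^{-1-\gamma_0}.\tag{31}$$
By (9), $\dot{\mathcal H}_N\le-c\mathcal H_N/t+Ct^{-1-\gamma_0}$ for $t\ge T_1$. Together with Theorem 1(a), **this proves Theorem 2(a).**

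We turn to (b). Let $f_0^N=\rho_0^{\otimes N}$ and $h=f_t^N/\rho_t^{\otimes N}$. Below, $\|\cdot\|_q$ with $q<\infty$ is the $L^q$ norm for the relevant power of $\rho_t$. For fixed $N$ and $\varepsilon$ the drift $b$ is bounded. By Girsanov's theorem, all norms $\|h\|_q$ are then locally bounded in time, which justifies the following computations by a spatial cutoff.

**Step 1: a $\chi^2$ bound.** We use Gross's hypercontractivity argument [BGL, §5.2]. Let $q=q(t)\in(1,2]$ and $g=h^q\rho^{\otimes N}/\|h\|_q^q$. Then
$$\frac d{dt}\log\|h\|_q=\frac{\dot q}{q^2}H(g|\rho^{\otimes N})+\frac{q-1}q\Big(\Phi_N(g)-\frac1qI(g|\rho^{\otimes N})\Big).\tag{32}$$
Choose $\dot q=c(q-1)/t$ with $c$ small, and $q(T_1)=1+\theta(T_1)$ as in Corollary 12. By (31), the right side of (32) is at most $Ct^{-1-\gamma_0}$. The exponent reaches $2$ at a time $T_2$ independent of $N$, and $\|h_{T_2}\|_2\le C$.

Put $\chi=\|h-1\|_2^2$ and $\mathcal E=\|\nabla h\|_2^2$. For $t\ge T_2$, (31) and (32) with $q=2$ give
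$$\dot\chi\le-\mathcal E+Ct^{-1-\gamma_0}(1+\chi).$$
Thus $\chi$ is bounded. Since $\chi\le Ct\mathcal E$, for every small enough $\gamma\in(0,\gamma_0)$ we get
$$\sup_{t\ge T_2}t^\gamma\chi(t)+\int_{T_2}^\infty t^\gamma\mathcal E(t)\,dt\le C.\tag{33}$$

**Step 2: reduction to one particle.** Write the Hoeffding decomposition
$$h=1+\sum_{\emptyset\ne A\subset\{1,\dots,N\}}\psi_{|A|}(x_A),$$
where each $\psi_j$ is symmetric and has $\rho$-mean zero in each variable. The summands are orthogonal, and so are their gradients. Hence
$$N\|\psi_1\|_2^2\le\chi,\qquad N\|\nabla\psi_1\|_2^2+\binom N2\|\nabla\psi_2\|_2^2\le\mathcal E.\tag{34}$$
Entropy is bounded by the $\chi^2$ divergence, and $\binom kj\le(k/N)^j\binom Nj$. Therefore
$$\mathcal H_k\le\sum_{j=1}^k\binom kj\|\psi_j\|_2^2\le k\|\psi_1\|_2^2+\frac{k^2}{N^2}\chi.$$
By (33), it remains to prove that $\|\psi_1\|_2^2\le Ct^{-\gamma}N^{-2}$ for large $t$.

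Put $F=\psi_1\rho=f^1_t-\rho_t$ and $\zeta(x)=\int K^\varepsilon(x-y)\psi_2(x,y)\rho(y)\,dy$. The equation for the first marginal reads
$$(\partial_t+u\cdot\nabla-\Delta)F=-\nabla\cdot(\rho U),\qquad U=\frac{N-1}N(K^\varepsilon*F+\zeta)-\frac1N(1+\psi_1)u^\varepsilon.\tag{35}$$
It follows that
$$\frac12\frac d{dt}\|\psi_1\|_2^2=-\|\nabla\psi_1\|_2^2+\int\nabla\psi_1\cdot U\rho.\tag{36}$$
Let $\psi$ have $\rho$-mean zero. Then (10) with $\ell=\infty$, Lemma 4 and the Poincaré inequality give
$$\|K^\varepsilon*(\psi\rho)\|_\infty\le C\int|\nabla(\psi\rho)|\le C\|\nabla\psi\|_2.\tag{37}$$
Applying this to $\psi_2(x,\cdot)$ and using (34), we get $\|\zeta\|_2\le C\sqrt{\mathcal E}/N$.

**Step 3: an $L^2$ bound at one time.** For one particle and $b=0$, computation (32) shows that $a\mapsto\mathcal S_{T_3,T_2}(a\rho_{T_2})/\rho_{T_3}$ is a contraction from $L^{3/2}(\rho_{T_2})$ to $L^2(\rho_{T_3})$, for a suitable constant $T_3>T_2$.

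On $[T_2,T_3]$, Theorem 1(b) gives
$$\int_{\{\psi_1\le1\}}\psi_1^2\rho+\int_{\{\psi_1>1\}}\psi_1\rho\le C\mathcal H_1\le CN^{-2}.$$
We also have $\|\psi_1\|_2^2\le C/N$ by (34). Cauchy–Schwarz on $\{\psi_1>1\}$ then gives $\|\psi_1\|_{3/2}\le C/N$.

By the Hardy–Littlewood–Sobolev inequality from $L^{3/2}(dx)$ to $L^6(dx)$ and the boundedness of $\rho$, we get $\|K^\varepsilon*F\|_2\le C/N$. Thus $\int_{T_2}^{T_3}\|U\|_2^2\,dt\le CN^{-2}$.

The function $\tilde F=F-\mathcal S_{t,T_2}F_{T_2}$ solves (35) with the same source and zero datum at $T_2$. As in (36), $\frac d{dt}\|\tilde F/\rho\|_2^2\le\|U\|_2^2$. Combining the two parts of $F$, we obtain
$$\|\psi_1(T_3)\|_2\le C/N.\tag{38}$$

**Step 4: decay.** By antisymmetry, $\int F\,x\cdot(K^\varepsilon*F)\,dx=0$. Integrate by parts and use (26), (37) and the Poincaré inequality:
$$\Big|\int\nabla\psi_1\cdot(K^\varepsilon*F)\rho\Big|=\Big|\int\psi_1\,v\cdot(K^\varepsilon*F)\rho\Big|\le Ct^{-\gamma_0}\|\nabla\psi_1\|_2^2.$$
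This constant does not depend on $T_1$. We may therefore assume that $T_1$ was chosen so that $Ct^{-\gamma_0}\le1/2$.

Next, $\int\nabla\psi_1\cdot u^\varepsilon\rho=-\int\psi_1\,u^\varepsilon\cdot s\,\rho$, and $\|u^\varepsilon\|_\infty\|\psi_1\|_2\le C\|\nabla\psi_1\|_2\le C\sqrt{\mathcal E}$. Hence
$$\Big|\int\nabla\psi_1\cdot(1+\psi_1)u^\varepsilon\rho\Big|\le C\big(t^{-1/2-\gamma_0}+\sqrt{\mathcal E}\big)\|\nabla\psi_1\|_2.$$
Insert these bounds and the bound on $\zeta$ into (36). Young's and Poincaré's inequalities give
$$\frac d{dt}\|\psi_1\|_2^2\le-\frac ct\|\psi_1\|_2^2+\frac C{N^2}\big(\mathcal E+t^{-1-2\gamma_0}\big).$$
Take $\gamma\le c$, multiply by $t^\gamma$ and integrate from $T_3$. By (33) and (38), $\|\psi_1\|_2^2\le Ct^{-\gamma}N^{-2}$. This proves the entropy bound in Theorem 2(b). The $L^1$ bound is Pinsker's inequality. ∎

## 8. Proof of Proposition 3

We return to system (1) and write points as $x=(x',x'')$. Let $\rho_0$ be uniform on a thin rectangle centred at $0$ and elongated along the first axis. Then $\rho_t$ is centred and has Gaussian tails. With $z=x-y$, symmetrisation gives
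$$\frac d{dt}\int x'x''\rho_t=\frac\kappa2\iint\frac{z'^2-z''^2}{|z|^2}\rho_t(x)\rho_t(y)\,dx\,dy.$$
The right side is positive for small $t$. Fix $t>0$ such that $\Delta:=\int x'x''(\rho_0-\rho_t)\ne0$.

Suppose $U$ has mean zero under $\rho_t^{\otimes k}$ and $\int e^{c|U|}\rho_t^{\otimes k}\le2$. Then $\log\int e^{\lambda U}\rho_t^{\otimes k}\le C\lambda^2$ for small $|\lambda|$. Since $\mathcal H_k(t)\le C$, the entropy inequality gives
$$\Big|\int U\,df_t^k\Big|\le C\sqrt{\mathcal H_k(t)}.\tag{39}$$

The interaction cancels in the sum of the positions, so $\sum_iX^i_t=\sum_iX_0^i+\sqrt2\sum_iW^i_t$. Taking the expected product of the two coordinates gives
$$\int x'x''\,df_t^1+(N-1)\int x_1'x_2''\,df_t^2=\int x'x''\rho_0 .$$
By (39) and Theorem 1, the first term tends to $\int x'x''\rho_t$. Therefore $(N-1)\int x_1'x_2''\,df_t^2\to\Delta$.

Now take
$$U=\frac1k\sum_{i\ne j\le k}x_i'x_j''=\Big(\frac1{\sqrt k}\sum_{i\le k}x_i'\Big)\Big(\frac1{\sqrt k}\sum_{i\le k}x_i''\Big)-\frac1k\sum_{i\le k}x_i'x_i''.$$
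Under $\rho_t^{\otimes k}$ it is centred and has an exponential moment, uniformly in $k$. For large $N$, (39) gives
$$\frac{(k-1)|\Delta|}{2N}\le\Big|\int U\,df_t^k\Big|\le C\sqrt{\mathcal H_k(t)}\qquad(2\le k\le N).\qquad\blacksquare$$
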